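\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\c{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\V{\mathcal{V}}
\def\E{\mathcal{E}}
\def\LL{\mathcal{L}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[]{Connections, Cremona Transformations and the Weyl Skew Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find generators for the automorphism group of the Weyl skew field $Q$, the common quotient field of the domains Morita equivalent to the first Weyl algebra. Modulo inner automorphisms, this group is generated by the Fourier transform and the automorphisms of the ring of rational differential operators. This is a birational version of Dixmier's theorem and a noncommutative analogue of the Noether--Castelnuovo theorem. We also extend the Makar-Limanov isomorphism to a surjective homomorphism from the group of area-preserving Cremona transformations onto $\Out Q$. This proves the two-dimensional case of a conjecture of Belov-Kanel and Kontsevich.
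\end{abstract}
\maketitle

Let $A_1:=\c\langle x,y\rangle/(yx-xy-1)$ be the first Weyl algebra, so that $y=\partial_x$, and let $Q$ be its skew field of fractions. Consider the following transformations, which we call \emph{elementary}:
\begin{equation}\label{gens}
\begin{gathered}
F:\,(x,y)\mapsto(y,\,-x)\ ,\qquad \Phi_p:\,(x,y)\mapsto(x,\,y+p(x))\ ,\\
M_g:\,(x,y)\mapsto(g(x),\,g'(x)^{-1}y)\ ,
\end{gathered}
\end{equation}
where $p\in\c(x)$ and $g\in\mathrm{PGL}_2(\c)$. By a theorem of Dixmier \cite{D}, the group $\Aut A_1$ is generated by $F$ and the $\Phi_p$ with polynomial $p$. Makar-Limanov \cite{ML} showed that the same formulas identify $\Aut A_1$ with the group of area-preserving polynomial automorphisms of the plane. Berest, Eshmatov and Eshmatov \cite{BEE}, answering a question of Stafford \cite{St}, extended these results to the domains $D_n$ Morita equivalent to $A_1$. Each $D_n$ is an order in $Q$, so all the groups $\Aut D_n$ lie in one group, $\Aut Q$.

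Our purpose is to prove the theorems of Dixmier and Makar-Limanov in this birational setting. All automorphisms below are linear over the ground field.

\begin{theorem}\label{T1}
The group $\Aut Q$ is generated by the inner automorphisms and the elementary transformations \eqref{gens}.
\end{theorem}

Expanding $p$ in partial fractions, we see that it suffices to take the inner automorphisms, $\Aut A_1$, the inversion $M_{1/x}$ and the twists $\Phi_{a/x}$, $a\in\c$.

Automorphisms of $Q$ and of its $q$-analogue were studied by Alev and Dumas \cite{AD1,AD2} and by Artamonov and Cohn \cite{AC}, but we know of no earlier description of $\Aut Q$. Rains \cite{R} has developed a birational geometry of noncommutative ruled surfaces, based on blowing up. The difficulty in Theorem~\ref{T1} is that an abstract automorphism of $Q$ is not known in advance to be built from blow-ups. Reduction modulo a prime also loses information: for $a\in\mathbb{Q}\setminus\Z$, the twist $\Phi_{a/x}$ is outer, but it becomes inner modulo almost every prime.

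Formulas \eqref{gens} also define elements of the group $\Cr_\omega$ of automorphisms of the field $\c(x,y)$ preserving $\omega=dx\wedge dy$. Belov-Kanel and Kontsevich \cite{BK} conjectured that the birational symplectomorphisms of $\c^{2n}$ act by outer automorphisms on the quotient field of the $n$-th Weyl algebra. For $n=1$ we prove this and more.

\begin{theorem}\label{T2}
$(a)$ The group $\Cr_\omega$ is generated by the transformations \eqref{gens}.

$(b)$ There is a unique homomorphism $\Cr_\omega\to\Out Q$ taking each of these transformations to the class of the automorphism given by the same formula. It is surjective.
\end{theorem}

On polynomial maps this homomorphism is induced by the Makar-Limanov isomorphism. It is not injective, since $\Phi_{1/x}$ acts on $Q$ as conjugation by $x$. Part $(a)$ is an additive counterpart of Blanc's theorem \cite{Bl} for the form $\omega/xy$.

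The idea of the proofs is to replace the pencil of rational curves defined by a Cremona map with a pencil of irreducible connections on $\PP^1$. The main point (Proposition~\ref{P1}) is that two general members of this pencil `do not intersect'. We then lower the rank by the algorithm of Katz \cite{K}, in the irregular form due to Arinkin \cite{A}.

\medskip

We first recall some facts about connections. A \emph{connection} is a $\c(x)[y]$-module of finite dimension (rank) over $\c(x)$. For $\ell\in\c(x)$, let $E(\ell)$ be the rank one connection with generator $e$ and relation $ye=\ell e$.

Let $u$ be a local coordinate at $p\in\PP^1$. A formal connection over $\c(\!(u)\!)$ is a direct sum of \emph{blocks} $(q,\alpha,j)$. Here the \emph{exponential} $q$ is a polynomial in $v^{-1}$ without constant term, where $v=u^{1/n}$ and $n$ is minimal; the \emph{exponent} $\alpha$ lies in $\c/\Z$; and the block is the direct image from $\c(\!(v)\!)$ of $e^qv^\alpha$ tensored with a unipotent Jordan block of \emph{size} $j$. It has rank $nj$, and it is irreducible if $j=1$. A formal connection $W$ of rank $r$ has $r$ exponentials $q_1,\dots,q_r$, counted with conjugates and multiplicities. We write $\deg q\in\mathbb{Q}$ for the order of the pole of $q$ in $u$, with $\deg0=0$, and put
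$$
\delta(W):=r+\textstyle\sum_i\deg q_i-h^0(W)\ ,
$$
where $h^0$ is the dimension of the space of horizontal sections. Thus $\delta(W)\ge0$, with equality only if $W$ is trivial.

A \emph{formal type} $\V$ of rank $r$ is a family of rank $r$ formal connections $\V_p$, $p\in\PP^1$, almost all trivial; the remaining points are \emph{singular}. Every connection has a formal type. For formal types of ranks $r'$ and $r$, we define the symmetric pairing
$$
\chi(\V',\V):=2rr'-\textstyle\sum_p\delta(\Hom(\V'_p,\V_p))\ .
$$
It is unchanged by M\"obius transformations, and by tensoring both arguments with a rank one connection.

For an $A_1$-module $S$, let $S^F$ be $S$ with $a\in A_1$ acting as $F^{-1}(a)$; the new coordinates are thus $\hat x=-y$, $\hat y=x$. If $S$ is simple and $L=\c(x)\otimes_{\c[x]}S\ne0$, then $L$ is irreducible and $S$ is its minimal extension. In that case we write $L^F$ for the connection of $S^F$. We use the following known results.

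\smallskip
(A) (Euler--Poincar\'e formula; see \cite{Ma,BE}.) For connections, $\chi(L',L)=h^0-h^1+h^2$, where $h^i$ is the dimension of the $i$-th de Rham cohomology of the minimal extension of $\Hom(L',L)$ to $\PP^1$. If $L$ and $L'$ are irreducible and $\chi(L',L)>0$, then $L\cong L'$.

\smallskip
(B) (\cite{Ma,BE}.) The rank of $L^F$ is $-\chi(E(c),L)$, for almost all $c\in\c$. If $L^F$ and $L'^F$ are nonzero, then $\chi(L'^F,L^F)=\chi(L',L)$. The last assertion is the invariance of the index of rigidity (\cite{BE}, Theorem~4.3), applied to $S$, $S'$ and $S\oplus S'$.

\smallskip
The next lemma plays the r\^ole of Noether's inequality. Its proof follows Arinkin's argument for rigid connections \cite{A}. What we add is the treatment of the borderline case $\chi=0$, which is the one that occurs for pencils.

\begin{lemma}\label{L1}
Let $\V$ and $\V'$ be formal types of rank $r\ge1$ with $\chi(\V',\V)\ge0$. Assume that at some point $p_0$ either

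$(a)$ $\V'$ is singular and $\V$ is not, or

$(b)$ $\V'$ has an exponential which $\V$ does not have.

\noindent
Then, after a M\"obius transformation and tensoring with a rank one connection, $\V$ satisfies one of the following:
\begin{enumerate}
\item[(i)] $\chi(E(0),\V)>0$;
\item[(ii)] $-\chi(E(\mu/(c-x)),\V)<r$ for some $\mu\notin\Z$ and almost all $c$;
\item[(iii)] $-\chi(E(c),\V)<r$ for almost all $c$.
\end{enumerate}
These operations and $\mu$ are constructed from the singular points, exponentials and exponents of $\V'$.
\end{lemma}

\begin{proof}
Let $q_1,\dots,q_r$ be the exponentials of $\V_p$, and let $V$ be an irreducible formal connection at $p$ of rank $n$ with exponential $q$. Let $d_i$ be the average of $\deg(\tilde q-q_i)$ over the $n$ conjugates $\tilde q$ of $q$. Put $\varepsilon_i=1/n^2$ if $q_i$ is one of these conjugates, and $\varepsilon_i=0$ otherwise. Since $h^0(\Hom(V,\V_p))\le n\sum\varepsilon_i$, we have
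\begin{equation}\label{mp}
m_p(V):=\tfrac1n\,\delta(\Hom(V,\V_p))\ \ge\ r+\textstyle\sum_i(d_i-\varepsilon_i)\ .
\end{equation}
Let $q^\flat$ be the part of $q$ preceding its first fractional power of $u$; if $n=1$, then $q^\flat=q$.

Suppose $n>1$, and subtract $q^\flat$ from $q$ and all the $q_i$. Then $s=\deg q$ has a denominator $b\ge2$ dividing $n$. The leading coefficients of the $\tilde q$ take $b$ values equally often. Hence $d_i\ge(1-1/b)s$ if $\deg q_i=s$, while $d_i=\max(s,\deg q_i)$ otherwise. Using $\varepsilon_i\le1/b^2$ and $bs\in\Z$, we get
\begin{equation}\label{est}
d_i-\varepsilon_i\ \ge\
\begin{cases}
1&\text{if } s>2\ ,\\
(\deg q_i-1)_+&\text{if } s<2\ ,
\end{cases}
\end{equation}
with strict inequality when $\varepsilon_i=0$. Indeed, $(1-1/b)s$ is at least $2-1/b-1/b^2$ for $s>2$. It exceeds $(s-1)_+$ by at least $(b-1)^2/b^2$ for $1<s<2$, and by at least $(b-1)/b^2$ for $s<1$. In particular, $m_p(V)\ge r$ whenever $n>1$.

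For each $p$, choose a composition factor $V_p$ of $\V'_p$ for which $m_p:=m_p(V_p)$ is smallest. As $h^0$ is subadditive in exact sequences, $rm_p\le\delta(\Hom(\V'_p,\V_p))$, with equality only if all the factors give the same value. Therefore $\sum m_p\le2r$. In case $(a)$ we take $V_{p_0}$ trivial instead. Then $m_{p_0}=0<\delta(\V'_{p_0})$, so $\sum m_p<2r$. In case $(b)$, if $\sum m_p=2r$, we may take for $V_{p_0}$ a factor whose exponential does not occur in $\V_{p_0}$. We call this the \emph{borderline case}. In it all $\varepsilon_i$ vanish at $p_0$, and $m_{p_0}>r$. Outside the borderline case, $\sum m_p<2r$.

Call $p$ \emph{special} if $V_p$ has rank greater than one, or if we are in the borderline case and $p=p_0$. By the above there is at most one special point, and we move it to $\infty$. Tensoring with a rank one connection, we make $V_p$ trivial at all finite points and arrange that $q^\flat=0$ for the exponential $q$ of $V_\infty$. Put $\Delta=\sum_{p\ne\infty}\delta(\V_p)$. Then $\Delta+m_\infty\le2r$, strictly except in the borderline case. With $q_i$ the exponentials at $\infty$, we have for almost all $c$
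$$
-\chi(E(c),\V)=\Delta+\textstyle\sum_i(\deg q_i-1)_+\ .
$$

If $q\ne0$, then $s>2$ is impossible: \eqref{mp} and \eqref{est} would give $m_\infty\ge2r$, strictly in the borderline case. So $s<2$, and $-\chi(E(c),\V)\le\Delta+m_\infty-r\le r$. The first inequality is strict in the borderline case and the second otherwise. This gives (iii).

If $q=0$ and we are in the borderline case, then every $\deg q_i$ is positive and $m_\infty=r+\sum\deg q_i$. This again gives (iii).

Finally, let $q=0$ and $\Delta+m_\infty<2r$. If $V_\infty$ is trivial, we have (i). Otherwise choose $\mu\notin\Z$ so that $E(\mu/(c-x))$ is isomorphic to $V_\infty$ at $\infty$. For nonsingular $c$, we get $-\chi(E(\mu/(c-x)),\V)=\Delta+m_\infty+r-2r<r$, which is (ii).
\end{proof}

We now attach a pencil of connections to an automorphism $\sigma\in\Aut Q$. Choose a countable algebraically closed field $k\subset\c$ over which $\sigma$ and $\sigma^{-1}$ are defined. Until the end of the proof of Theorem~\ref{T1}, $A$ and $Q$ denote the Weyl algebra and the Weyl skew field over $k$. An $A$-module is \emph{torsion} if each of its elements is killed by a nonzero element of $A$. Put
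$$
z:=\sigma(x)\ ,\qquad w:=\sigma(y)\ ,\qquad K:=k(z)\ .
$$
The embedding $Q\subset k(x)(\!(y^{-1})\!)$ shows that the centralizer of $x$ is $k(x)$; hence that of $z$ is $K$. We regard $Q$ as a module over $A_K=A\otimes_kK$, with $A$ acting on the left and $K$ on the right.

\begin{lemma}\label{L2}
The module $Q$ has a smallest nonzero submodule $S=S(\sigma)$. It is holonomic and absolutely simple, $Q/S$ is torsion, and $Sw\subseteq S$.
\end{lemma}

\begin{proof}
Given $0\ne d\in Q$, write $dzd^{-1}=a^{-1}b$ with $a,b\in A$. Then $a\otimes z-b\otimes1$ kills $d$, so $d$ generates a holonomic module, which has finite length. Thus $Q$ contains a simple submodule $S$. By the Ore condition, $Q/S$ is torsion and $S$ meets every nonzero submodule. An endomorphism of $S$ extends to $Q\otimes_AS=Q$ as right multiplication by an element commuting with $z$. So $\mathrm{End}\,S=K$, and $S$ is absolutely simple. Finally, $s\mapsto sw$ induces an $A_K$-linear map $S\to Q/S$. It is zero, because $S$ is simple and not torsion.
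\end{proof}

The operator $\nabla s:=-sw$ is a connection in the variable $z$ on $S$, commuting with $A$. For $t\in\c\setminus k$, let $S_t:=S\otimes_K\c$, where $z\mapsto t$, and let $L_t=L_t(\sigma)$ be its connection. The module $S_t$ is simple over $A_1$. It has no $A$-torsion, since it embeds in $Q\otimes_K\c$. By absolute simplicity, $S_t$ does not change if $k$ is enlarged to a field not containing $t$. We call the rank $r(\sigma)$ of $L_t$ the \emph{rank} of $\sigma$.

If $\tau\in\Aut A$, then $S(\tau\sigma)=\tau(S(\sigma))$. The same holds for $k(x)S(\sigma)$ when $\tau=\Phi_p$ or $M_g$, since this is the smallest nonzero $k(x)[y]\otimes K$-submodule of $Q$. Also $S(\Ad(d)\sigma)=S(\sigma)d^{-1}$, where $\Ad(d)a=dad^{-1}$. Thus inner automorphisms do not change $L_t$, the $M_g$ act on it by M\"obius transformations, and
$$
L_t(F\sigma)=L_t(\sigma)^F\ ,\qquad L_t(\Phi_p\sigma)=L_t(\sigma)\otimes E(-p)\ .
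$$
Let $G$ be the group generated by the inner and elementary automorphisms.

\begin{lemma}\label{L3}
If $r(\sigma)=0$, then $\sigma\in G$. If moreover $S_t\cong A_1/A_1(x-t)$, then $\sigma=\Ad(d)\Phi_p$ with $d$ and $p$ defined over $k$.
\end{lemma}

\begin{proof}
Being absolutely simple, $S$ is supported at a point $x=\xi(z)\in K$. So $xd=d\,\xi(z)$ for some $0\ne d\in S$. After composing $\sigma$ with $\Ad(d)$, we have $x=\xi(z)$. Then $z$ commutes with $x$, so $z\in k(x)$ and $\xi$ is a M\"obius transformation. Replacing $\sigma$ by $\sigma M_\xi$, we get $z=x$. Now $w-y$ commutes with $x$, so $\sigma=\Phi_p$. Under the second assumption, $\xi$ is the identity.
\end{proof}

\begin{lemma}\label{L4}
If $r(\sigma)>0$, then $L_t$ has a singular point or an exponential which is not defined over $k$.
\end{lemma}

\begin{proof}
Suppose not, and let $0\ne h\in k[x]$ vanish at the finite singular points. Then $S[h^{-1}]\subset Q$ is a free $K[x,h^{-1}]$-module of rank $r(\sigma)$, stable under $\nabla$.

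Let $p$ be a zero of $h$ or $\infty$. Extend scalars to $\bar K(\!(u^{1/n})\!)$, so that all the exponentials $q$ at $p$ are unramified, and put $\theta_q=u\partial_u-u\,dq/du$. Fix representatives for $\bar K/\frac1n\Z$. The generalized eigenvectors of the $\theta_q$ whose eigenvalues are among these representatives span a lattice $\Lambda_p$ over $\bar K[\![u^{1/n}]\!]$. Since $q$ is defined over $k$, the operator $\nabla$ commutes with $\theta_q$, and $[\nabla,\theta_q-\alpha]$ is a scalar for $\alpha\in\bar K$. Hence $(\theta_q-\alpha)^jv=0$ implies $(\theta_q-\alpha)^{j+1}\nabla v=0$. It follows that $\nabla\Lambda_p\subseteq\Lambda_p$.

For large $N$, the elements of $S[h^{-1}]$ lying in $u^{-N}\Lambda_p$ for all these $p$ form a nonzero finite-dimensional right $K$-subspace of $Q$. It is stable under right multiplication by $w$. This is impossible, because $s,sw,sw^2,\dots$ are right linearly independent over $K$ for $s\ne0$.
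\end{proof}

The following is the key step.

\begin{proposition}\label{P1}
Suppose that $r(\tau\sigma)>0$ for all $\tau\in G$, and let $t\notin k$. Then $\chi(L_t,L_{t'})\ge0$ for all $t'$ outside a countable set.
\end{proposition}

\begin{proof}
The module $S$ is a quotient of $A_K/A_Kf$ for some $f\ne0$. By (B), a linear symplectic change of $x,y$ over $k$ does not affect $\chi(L_t,L_{t'})$. So we may assume that $f$ is monic in $y$. Then $S$ is finitely generated, and hence free, over $K[x]$. Clearing denominators, we obtain from $(S,\nabla)$ a flat bundle $\LL$ on $\mathbb{A}^1\times T$, where $T$ is a nonempty open subset of the $z$-line over $k$. We will shrink $T$ when necessary; note that always $t\in T(\c)$.

Let $\E=\Hom(S_t,\LL)$, a flat bundle on $\mathbb{A}^1\times T_\c$, and let $\pi$ be the projection to $T_\c$. Consider the holonomic module
$$
N(\E):=H^0\pi_+\E=\mathrm{coker}\,(\partial_x:\E\to\E)\ .
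$$
Let $\Delta_t$ be the simple $D$-module on $T_\c$ supported at $t$. We claim:

\smallskip
$(*)$ \emph{$\Delta_t$ is a composition factor of every nonzero submodule of $N(\E)$, and it occurs in $N(\E)$ at most once.}
\smallskip

Shrinking $T$, we may assume that $N(\E)$ has no $k[z]$-torsion. Then it embeds in its localization $\Ext^1_{A_1}(S_t,S\otimes_k\c)$. Put $Q_\c=Q\otimes_k\c$. As $S_t$ is simple without $A$-torsion and $Q/S$ is torsion, we have $\Hom_{A_1}(S_t,(Q/S)\otimes_k\c)=0$. Since $Q\otimes_AS_t=Q_\c/Q_\c(z-t)$, we get an embedding
$$
N(\E)\ \hookrightarrow\ \Ext^1_{A_1}(S_t,Q_\c)\ =\ Q_\c/(z-t)Q_\c\ =:\ W\ .
$$
Under it, $z$ and $\nabla$ act as right multiplication by $z$ and $-w$.

Now we use that $\sigma$ is surjective: $Q$ is also the quotient field of $A'=\sigma(A)$. Hence $W=\Delta_t\otimes_{A'}Q$, where $\Delta_t=A'_\c/(z-t)A'_\c$. No nonzero element of $(z-t)A'_\c$ is defined over $k$, so the simple module $\Delta_t$ has no $A'$-torsion and embeds in $W$. The quotient $W/\Delta_t$ is $A'$-torsion, so it has no subquotient isomorphic to $\Delta_t$. Also $W$ has no $A'$-torsion, so each nonzero submodule contains $\Delta_t$. This proves $(*)$.

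Next, $(*)$ holds for the dual bundle $\E^\vee$. Let $a\mapsto a^*$ be the anti-involution of $Q$ with $x^*=x$, $y^*=-y$, and put $\tilde\sigma(a)=\sigma(a^*)^*$. The dual connection $S^\vee$ is $\Ext^1_{A_K}(S,A_K)$, made into a left module by this anti-involution. It is simple, and its localization $Q\otimes_AS^\vee$ is $Q$, with $z$ acting as right multiplication by $z^*=\tilde\sigma(x)$. Therefore $S^\vee\cong S(\tilde\sigma)$. The two connections in $z$ on this module differ by an endomorphism, that is, by an element of $K$. So, after shrinking $T$, the bundle $\E^\vee$ is the bundle $\E$ attached to $\tilde\sigma$, tensored with a rank one connection on $T$. Such a tensor product does not affect $(*)$.

Let $I(\E)\subseteq N(\E)$ be the image of the canonical map $H^0\pi_!\E\to H^0\pi_+\E$. Duality of holonomic modules exchanges $\pi_!$ and $\pi_+$ (see \cite{HTT}, Ch.~3), so the dual of $I(\E)$ is $I(\E^\vee)$. Thus $\Delta_t$ is a composition factor of every nonzero submodule and of every nonzero quotient of $I(\E)$. Since it occurs at most once, $I(\E)$ is $0$ or $\Delta_t$. In either case its generic fibre is zero. By generic base change, the fibre at a general $t'$ is the image of $H^1_c\to H^1$ for the connection $\Hom(L_t,L_{t'})$ on $\mathbb{A}^1$. This image is the first cohomology of the minimal extension to $\PP^1$. So $h^1=0$ in (A), and $\chi(L_t,L_{t'})\ge0$.
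\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Suppose the theorem is false, and choose $\sigma\notin G$ of smallest rank $r$. By Lemma~\ref{L3}, we have $r(\tau\sigma)>0$ for all $\tau\in G$. Take $t,t'$ algebraically independent over $k$, with $\chi(L_{t'},L_t)\ge0$, and let $k'$ be the algebraic closure of $k(t')$. The formal types of $L_{t'}$ and $L_t$ are defined over $k'$ and $\overline{k(t)}$ respectively, and these two fields intersect in $k$. By Lemma~\ref{L4}, condition $(a)$ or $(b)$ of Lemma~\ref{L1} holds for $\V'=L_{t'}$ and $\V=L_t$.

The operations of Lemma~\ref{L1} are defined over $k'$, and $t\notin k'$. So we may replace $k$ by $k'$, and compose $\sigma$ with some $M_g$ and $\Phi_p$ without changing its rank, to make $L_t$ satisfy (i), (ii) or (iii).

In case (i), (A) gives $L_t\cong E(0)$. Then $S_t\cong\c[x]$ has $A$-torsion, which is impossible. In case (iii), (B) gives $r(F\sigma)<r$. In case (ii), note that $E(\mu/(c-x))^F\cong E(c+\mu/x)$. By (B), for general $c$,
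$$
r(F\Phi_{\mu/x}F\sigma)=-\chi(E(c+\mu/x),L_t^F)=-\chi(E(\mu/(c-x)),L_t)<r\ .
$$
Both of these contradict the choice of $\sigma$.
\end{proof}

We turn to the commutative case. Let $\sigma\in\Cr_\omega$ and its inverse be defined over $k$, and again put $z=\sigma(x)$, $w=\sigma(y)$. For $t\notin k$, let $C_t$ be the smooth projective model of the curve $z=t$. It is a line with coordinate $w$, and we write $P_\infty$ for the point $w=\infty$. Let $r(\sigma)$ be the degree of $x$ on $C_t$. If $r(\sigma)=0$, then $k(x)=k(z)$, and the equality $dz\wedge dw=\omega$ shows that $\sigma$ is a product of some $M_g$ and $\Phi_p$.

Suppose $r(\sigma)>0$, and let $\lambda$ be the restriction of $y\,dx$ to $C_t$. Let $P\in C_t$ lie over $p\in\PP^1$ with ramification index $m$, and put $s=u^{1/m}$. Write
$$
\lambda=dq+\rho\,\frac{ds}{s}+(\gamma+O(s))\,ds\ ,
$$
where $q$ is a polar part. The coefficients are algebraic functions of $t$. The equality $dz\wedge dw=\omega$ says that the derivative of $\lambda$ in $t$, at fixed $x$, is $-dw$. Now $w$ is a local coordinate at $P\ne P_\infty$ and has a simple pole at $P_\infty$. Comparing coefficients, we find that $\rho\in k$ always, and:

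\smallskip
$(\alpha)$ Let $p\in\PP^1(k)$. If $P\ne P_\infty$, then $q$ is defined over $k$ and $\gamma\notin k$. If $P=P_\infty$, then the coefficient of $s^{-1}$ in $q$ is not in $k$.

\smallskip
$(\beta)$ Let $p\notin\PP^1(k)$. Then $y$ is finite at $P\ne P_\infty$ and has a simple pole at $P=P_\infty$.

\smallskip\noindent
For $(\beta)$ we take $u=x-p(t)$ and use $\partial_t|_x=\partial_t|_u-p'(t)\partial_u$.

Fix $\hbar\in\c$ transcendental over all the other data. We define a formal type $\V_t=\V_t(\sigma)$ of rank $r(\sigma)$. A point $P$ over $p\in\PP^1(k)$ contributes the block
\begin{equation}\label{block}
\Big(\,\frac q\hbar\ ,\ \frac{\rho}{j\hbar}+\frac{n-1}2\ ,\ j\,\Big)\ ,\qquad j=m/n\ ,
\end{equation}
where $n$ is the ramification index of $q$. At $p\notin\PP^1(k)$ the type is trivial, unless $p=x(P_\infty)$. There we take the block $(0,\rho/\hbar,1)$ if $m=1$, or $(0,0,2)$ if $m>1$, together with trivial blocks. In both cases $\delta=1$. The type $\V_t$ does not change if $k$ is enlarged to a field not containing $t$. Composing $\sigma$ with $M_g$ applies a M\"obius transformation to $\V_t$, and composing with $\Phi_p$ tensors it with $E(-p/\hbar)$.

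\begin{lemma}\label{L5}
$(a)$ If $t,t'$ are algebraically independent over $k$, then $\chi(\V_{t'},\V_t)=0$.

$(b)$ If $\ell\in k(x)$, then $-\chi(E(\ell/\hbar),\V_t)$ is the number of zeros of $y-\ell(x)$ on $C_t$ lying over points outside $\PP^1(k)$.
\end{lemma}

\begin{proof}
Let $C'$ be $C_{t'}$ or the graph $y=\ell(x)$, with formal type $\V'$ of rank $r'$. Let $\Pi$ be the product of the differences $\lambda_i-\lambda'_{i'}$ over all branches of $C_t$ and $C'$. It is a nonzero rational section of $(\Omega^1_{\PP^1})^{\otimes rr'}$, so $\sum_p\ord_p\Pi=-2rr'$.

Let $p\in\PP^1(k)$. If two branches have different $q$ or different $\rho/m$, their difference has order $-1-\deg(q-q')$ in $u$. Otherwise $(\alpha)$ shows that $\gamma\ne0$, that $\gamma'\ne0$ if $m'>1$, and that $\gamma$ and $\gamma'$ cannot cancel. The order is then $-1+1/\max(m,m')$. Two points with the same $q$ and $\rho/m$ give $njj'$ such pairs of branches. The terms $1/\max(m,m')$ add up to $\min(j,j')$, which is the dimension of the space of homomorphisms between the two blocks. Between other pairs of blocks there are no nonzero homomorphisms, by the choice of $\hbar$. Hence $\ord_p\Pi=-\delta(\Hom(\V'_p,(\V_t)_p))$.

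For $p\notin\PP^1(k)$, $(\beta)$ gives the same formula, plus the number of intersections of $C_t$ and $C'$ over $p$. Summing over $p$ proves $(b)$. For $(a)$, note that the curves $z=t$ and $z=t'$ meet only at the indeterminacy points of $z$, which are defined over $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}$(a)$]
We use induction on $r=r(\sigma)$, and may assume $r>0$. By Lemma~\ref{L5}$(a)$, and by $(\alpha)$ and $(\beta)$ at $P_\infty$, Lemma~\ref{L1} applies to $\V_{t'}$ and $\V_t$. Its twist is of the form $E(\ell/\hbar)$, with $\ell$ defined over $\overline{k(t')}$. So after enlarging $k$ and composing $\sigma$ with some $M_g$ and $\Phi_p$, the type $\V_t$ satisfies (i), (ii) or (iii). Lemma~\ref{L5}$(b)$ excludes (i).

In case (ii), write the constant as $\mu/\hbar$, and put $\tau=F\Phi_{\mu/x}F$, $\tilde x=x+\mu/y$ and $\ell_c=\mu/(c-x)$. In case (iii), put $\tau=F$, $\tilde x=y$ and $\ell_c=c$. Then $\tau^{-1}(x)=-\tilde x$, so $r(\tau\sigma)$ is the degree of $\tilde x$ on $C_t$.

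Take $c$ transcendental over $k(t)$, and let $k''=\overline{k(c)}$. The points of $C_t$ with $\tilde x=c$ are zeros of $y-\ell_c$. At such a point $x\notin k''$. For otherwise $(x,y)$ would be a $k''$-point, not defined over $k$, at which $z=t\notin k''$. By Lemma~\ref{L5}$(b)$ over $k''$, we get $r(\tau\sigma)\le-\chi(E(\ell_c/\hbar),\V_t)<r$.
\end{proof}

To compare the two groups, we need the explicit stationary phase formula (\cite{Sa}, Theorem~3.9 and Sect.~5; see also \cite{BE}). Define the \emph{essential blocks} of a formal type to be all its blocks, except that each block $(0,0,j)$ at a finite point is shortened to $(0,0,j-1)$, and discarded if $j=1$. The essential blocks determine the formal type.

\smallskip
(C) If $L$ is irreducible and $L^F\ne0$, the essential blocks of $L$ and $L^F$ are in a size-preserving bijection. A block with exponential $0$ at a finite point $p$ corresponds to a block with exponential $p\hat x$ at $\infty$ and the same exponent. A block with exponential $cx$ at $\infty$ corresponds in the same way to one with exponential $0$ at $\hat x=-c$. Any other block $(q,\alpha,j)$ corresponds to $(\hat q,\ \alpha+(\hat n-n)/2,\ j)$. Here $\hat q$ is the Legendre transform of $q$, that is, the polar part of $q-xy$ on the formal curve $y=dq/dx$, expressed through $\hat x=-y$. The numbers $n$ and $\hat n$ are the degrees of the two coordinates on this curve.

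\smallskip
For a word $\tau$ in the generators \eqref{gens}, let $\tau_\hbar\in\Aut Q$ be obtained by applying the same formulas to the pair $(x,\hbar y)$. Thus $\Phi_p$ becomes $\Phi_{p/\hbar}$, $M_g$ is unchanged, and $F$ becomes $(x,y)\mapsto(\hbar y,-x/\hbar)$.

We call $\sigma\in\Cr_\omega$ \emph{good} if $r(\sigma)>0$ and $P_\infty$ lies over $\PP^1(k)$. By $(\beta)$, if $\sigma$ is not good, then the valuation of $k(x,y)=k(z,w)$ given by the degree in $w$ coincides with the degree in $y$.

\begin{lemma}\label{L6}
Let $\sigma$ be a word and $\tau$ a generator, with $\sigma$ and $\tau\sigma$ good. If $L_t(\sigma_\hbar)$ has formal type $\V_t(\sigma)$, then $L_t(\tau_\hbar\sigma_\hbar)$ has formal type $\V_t(\tau\sigma)$.
\end{lemma}

\begin{proof}
This is clear for $\Phi_p$ and $M_g$, so let $\tau=F$. We check that the essential blocks of $\V_t(\sigma)$ and $\V_t(F\sigma)$ are related as in (C), with $\hbar y$ in place of $y$. The two curves are the same, with $\hat x=-y$, $\hat y=x$ and $\hat\lambda=\lambda-d(xy)$. In particular, the residues $\rho$ agree.

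Let $P$ lie over a finite $p\in k$, with $q=0$. If $\rho\ne0$, then $y$ has a pole of order $m$. If $\rho=0$, then $\gamma\ne0$ by $(\alpha)$, so $y$ has a pole of order $m-1$, and is finite if $m=1$. In both cases the order of the pole is the size of the essential block. When it is positive, $\hat q=p\hat x$. This is the first rule of (C). By goodness and $(\beta)$, we see that for both maps the essential blocks are indexed by the same set, the poles of $x$ and $y$ on $C_t$. The second rule follows from the first by exchanging the two coordinate systems.

At any other point of this set, $\int\lambda-q$ has at most a logarithmic singularity. It therefore does not affect the polar part of the Legendre transform, and we obtain the $\hat q$ of (C). Moreover $\hat m/m=\hat n/n$, since both ratios are read off from the leading terms. So $\hat\jmath=j$, and the exponent in \eqref{block} changes by $(\hat n-n)/2$, as required.

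Finally, the rank given by (B) is the number of poles of $y$ on $C_t$, which is $r(F\sigma)>0$. Hence (C) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}$(b)$]
Uniqueness follows from part $(a)$, and surjectivity from Theorem~\ref{T1}. The inverse of a generator is a product of generators, by the same formula in both groups. So it remains to show that a word $\tau=\tau^{(N)}\cdots\tau^{(1)}$ which is trivial in $\Cr_\omega$ defines an inner automorphism of $Q$. Let $k$ be a field of definition of its letters, and take $t$ and $\hbar$ algebraically independent over $k$.

For $a\in k$, put $\sigma^a=\Phi_{-ax}F$, so that $(z,w)=(y-ax,-x)$. The valuations defined by the degree in $w$ are distinct for distinct $a$. Therefore all the maps $\tau^{(i)}\cdots\tau^{(1)}\sigma^a$ are good, except for finitely many $a$. The connection $L_t(\sigma^a_\hbar)=E((t+ax)/\hbar)$ has formal type $\V_t(\sigma^a)$. By Lemma~\ref{L6}, so does $L_t(\tau_\hbar\sigma^a_\hbar)$. A rank one connection is determined by its formal type, so
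\begin{equation}\label{fix}
L_t(\tau_\hbar\sigma^a_\hbar)\cong L_t(\sigma^a_\hbar)\qquad\text{for almost all }a\ .
\end{equation}

Fix such an $a$, and put $\eta=(\sigma^a)^{-1}\tau\sigma^a$. Since $\sigma^a_\hbar\in\Aut A_1$, \eqref{fix} gives $S_t(\eta_\hbar)\cong A_1/A_1(x-t)$. By Lemma~\ref{L3}, $\eta_\hbar=\Ad(d)\Phi_p$. The word $\eta$ is also trivial in $\Cr_\omega$. Applying \eqref{fix} to it, we find that $E(p)$ is trivial. So $p$ is the logarithmic derivative of a rational function, and $\Phi_p$ is inner. Thus $\tau_\hbar=\Ad(d')$, with $d'$ defined over $\overline{k(\hbar)}$.

It remains to specialize $\hbar$ to $1$. Extend the $(\hbar-1)$-adic valuation to $\overline{k(\hbar)}$. Extend it further to the Weyl algebra over this field, by taking the smallest valuation of a coefficient, and then to the Weyl skew field. The residue skew field is the Weyl skew field over $k$. Each letter of $\tau_\hbar$ preserves this valuation and reduces to the corresponding automorphism \eqref{gens}. Multiplying $d'$ by a scalar, we may assume that it is a unit. Its reduction then implements $\tau$.
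\end{proof}

Here are some examples of small rank. For $\sigma=F$, we have $L_t=E(t)$, whose exponential $tx$ moves with $t$. Since $L_t(\Phi_{a/x}F)=E(t-a/x)$, the twist $\Phi_{a/x}$ is inner exactly when $a\in\Z$.

For $\sigma:(x,y)\mapsto(x+\mu y^{-1},y)$ with $\mu\notin\Z$, we get $L_t=E(\mu/(t-x))$. This is the kernel of Katz's middle convolution, and here it is a singular point that moves. For nonzero $\mu\in\Z$, the automorphism is inner and has rank $0$, although the corresponding Cremona map has rank $1$. This drop of rank is the reason for working with a transcendental $\hbar$ above.

For rank two, take $z=(xy+a)y$ and $w=-xy\,z^{-1}$. Then $[w,z]=1$, and $z,w$ generate $Q$. The connection $L_t$ is the Bessel equation $x\psi''+a\psi'=t\psi$, with exponentials $\pm2\sqrt{tx}$ at $\infty$. In the proof of Lemma~\ref{L1} we have $\Delta=1$ and $m_\infty=3$, so this is the borderline case. One Fourier transform lowers the rank to $1$.

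\medskip
We close with some questions.

\medskip
1. Is the kernel of $\Cr_\omega\to\Out Q$ the normal closure of $\Phi_{1/x}$? We know only that it contains this subgroup.

2. Find defining relations for the generators \eqref{gens}. Is there a decomposition of $\Out Q$ as an amalgam, extending those of the groups $\Aut D_n$ in \cite{BEE}?

3. The construction of $S(\sigma)$ makes sense for the quotient field of the quantum plane, where it yields a pencil of $q$-difference modules. Does the analogue of Proposition~\ref{P1} hold there? One may ask the same for the Sklyanin skew field.

4. The proof of Proposition~\ref{P1} uses the surjectivity of $\sigma$ in an essential way, and $Q$ has proper endomorphisms, such as $(x,y)\mapsto(x^2,(2x)^{-1}y)$. Our results therefore do not settle the conjecture of \cite{BEE} that every homomorphism $D_n\to D_m$ is an isomorphism. (A proof of the case $n=m=0$ is claimed in \cite{Z}.) Which pencils of connections arise from proper endomorphisms of $Q$?

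\end{document}
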